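\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\usepackage[colorlinks,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\OO}{\mathcal O}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Covering Euclidean Space by Finitely Many Rotations\\ of a Periodic Set}
\author{Claude}
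\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Manners solved the pyjama problem by showing that finitely many rotations of a pattern of thin parallel stripes cover the plane. We solve the problem for every open periodic pattern, in every dimension. Let a compact connected Lie group $G$ act orthogonally on $\R^d$ without non-zero fixed vectors. Then finitely many $G$-images of an open periodic set cover $\R^d$ if and only if the set meets every $G$-orbit. We also determine the closed subgroups of $\R^d$ all of whose uniform neighbourhoods have this property. The results are deduced from a rigidity theorem of Furstenberg--Berend type: every non-empty closed $G$-invariant subset of the Bohr compactification of $\R^d$ contains a point of $\R^d$.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

\subsection{Background}

Let $\|t\|$ denote the distance from $t\in\R$ to the nearest integer. The {\it pyjama stripe} of half-width $\epsilon$ is the set $\{z\in\C:\|\re z\|<\epsilon\}$. Iosevich, Kolountzakis and Matolcsi \cite{IKM07}, who studied coverings of the plane by rotations of a lattice of discs, asked whether finitely many rotations of this set about the origin cover the plane. Malikiosis, Matolcsi and Ruzsa \cite{MMR13} proved that they do when $\epsilon>\frac15$. The full answer is the following.

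\begin{theorem}{\rm(Manners \cite{M15}, '15)}\label{manners} For every $\epsilon>0$, finitely many rotations of the pyjama stripe of half-width $\epsilon$ cover the plane.\end{theorem}

Kravitz and Leng \cite{KL25} later made this quantitative, with a triple exponential bound on the number of rotations. Both proofs rest on analogues of a classical rigidity theorem.

\begin{theorem}{\rm(Furstenberg \cite{F67}, '67)} An infinite closed subset of $\R/\Z$ that is invariant under multiplication by $2$ and by $3$ is the whole circle.\end{theorem}

Berend \cite{B83} extended Furstenberg's theorem to commuting endomorphisms of tori, assuming among other things that every eigendirection is expanded by some element. Rotations necessarily violate this assumption. Toral actions with isometric directions were studied by Wang \cite{W12}, and Manners proved a result of this kind for a solenoid attached to $\Q(\mathrm i)$.

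Theorem \ref{manners} is one case of a general question: {\it which periodic sets cover the space after finitely many rotations?} Some further cases follow from it. For instance, neighbourhoods of $\Z^k\times\R^{d-k}$ with $k<d$ can be handled by applying it in $k$ coordinate planes in turn. But its proof uses the special arithmetic of the stripe, which has only one fundamental frequency. A general periodic set has several, and their ratios may be transcendental. Moreover, in higher dimensions the group of rotations is not abelian. To our knowledge the general question has not been answered, even in the plane.

\subsection{Statement of main results}

We show that the obvious necessary condition is sufficient. Throughout, $V$ is a finite-dimensional Euclidean space. A subset of $V$ is {\it periodic} if it is invariant under translation by a lattice of full rank.

\begin{condition}\label{condG} $G$ is a compact connected Lie group acting continuously on $V$ by linear isometries, and no non-zero vector is fixed by $G$.\end{condition}

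\begin{theorem}\label{cover} Assume Condition \ref{condG} and let $E\subset V$ be open and periodic. Then $V=g_1E\cup\dots\cup g_NE$ for some $g_1,\dots,g_N\in G$ if and only if $E$ meets every $G$-orbit.

In particular, for $d\geq2$, finitely many rotations of an open periodic set cover $\R^d$ if and only if it contains a vector of every length $r\geq0$.\end{theorem}

No assumption is made on the lattice. For example, let $\Lambda\subset\R^2$ be any lattice and $v\in\Lambda\setminus\{0\}$. The pattern of dashes $\Lambda+[0,\frac12]v$ contains vectors of all lengths, so the theorem applies to its $\epsilon$-neighbourhood for every $\epsilon>0$.

The pyjama stripe is the $\epsilon$-neighbourhood of a closed subgroup. For such sets the criterion is linear. Write $B_\epsilon$ for the open ball of radius $\epsilon$ about the origin.

\begin{theorem}\label{subgroup} Let a compact connected Lie group $G$ act continuously on $V$ by linear isometries. Let $H<V$ be a closed subgroup with identity component $H^0$. The following are equivalent.

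(i). For every $\epsilon>0$, finitely many $G$-images of $H+B_\epsilon$ cover $V$.

(ii). $H$ spans $V$, and every $G$-orbit meets $H^0$.\end{theorem}

For $G=SO(d)$ acting on $\R^d$, $d\geq2$, condition (ii) says that $H$ spans $\R^d$ and is not discrete. Other representations give statements such as the following.

\begin{corollary}\label{examples} Let $d\geq2$ and $\epsilon>0$.

(i). There is a finite set $\Theta$ of unit vectors in $\R^d$ such that for all $x_1,\dots,x_{d-1}\in\R^d$, some $u\in\Theta$ satisfies $\|\langle u,x_i\rangle\|<\epsilon$ for every $i$. If $\epsilon\leq\frac1{2\sqrt d}$, this is false for $d$ vectors.

(ii). There is a finite set $\Theta\subset SO(d)$ such that for every real symmetric $d\times d$ matrix $S$ there is $g\in\Theta$ for which all off-diagonal entries of $gSg^{-1}$ are within $\epsilon$ of integers.\end{corollary}

These results come from a theorem in topological dynamics.

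\begin{definition} For an abelian group $W$, let $\widehat W$ be the compact group of all homomorphisms $W\to\T=\R/\Z$, with the topology of pointwise convergence. Thus $\widehat V$ is the {\bf Bohr compactification} of $V$. Its {\bf continuous} elements are the characters
$$j(x):\lambda\mapsto\langle x,\lambda\rangle\bmod 1,\qquad x\in V.$$
The group $G$ acts on $\widehat V$ by homeomorphisms: $(g\chi)(\lambda)=\chi(g^{-1}\lambda)$.\end{definition}

\begin{theorem}\label{rigid} Assume Condition \ref{condG}, and let $Z\subset\widehat V$ be non-empty, closed and $G$-invariant.

(i). $Z$ contains a continuous character.

(ii). If $G$ is semisimple and $V$ is irreducible, then either $Z=\widehat V$, or $Z=j(C)$ for a compact set $C\subset V$.\end{theorem}

Part (i) says that the minimal sets are exactly the ordinary orbits $j(Gx)$. Part (ii) applies to $SO(d)$ acting on $\R^d$ for $d\geq3$.

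\begin{remark} The proofs use compactness and give no bound on the number of rotations. They do not use Theorem \ref{manners}.\end{remark}

\subsection{Organization of paper and notations}

The passage from a covering problem to a compact group of characters follows \cite{MMR13} and \cite{M15}, and the use of Furstenberg-type rigidity for it is due to Manners. Our main observation is that one fixed six-dimensional torus detects every discontinuous character of the plane. The reason is that each vector of length at most $2$ is a sum of two unit vectors.

In \S\ref{torus} we construct this torus, with an action of $\Z^2$ by units of modulus one, and describe its closed invariant sets. In \S\ref{cosets} we show that a closed invariant set containing a discontinuous character contains a coset of a large subgroup, and we explain how to enlarge the subgroup. The group $SO(2)$ is treated in \S\ref{plane}, where a recurrence argument deals with transcendental rotations. Theorem \ref{rigid} is proved in \S\ref{general} and the covering results in \S\ref{covering}.

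\begin{notation} We use the following conventions.
\begin{itemize}
\item $\Qb\subset\C$ is the field of algebraic numbers, $U$ is the unit circle in $\C$, and $U_0=U\cap\Qb$.
\item For a subgroup $A<W$, its annihilator in $\widehat W$ is $A^\perp$. For $Z\subset\widehat W$, the set of restrictions to $A$ is $Z|_A\subset\widehat A$.
\item Measures are Radon probability measures. For $\mu$ on $\widehat W$ and $\lambda\in W$ we put $\hat\mu(\lambda)=\int e^{2\pi\mathrm i\chi(\lambda)}\,\mathrm d\mu(\chi)$. If $\hat\mu$ vanishes outside $A$, then $\mu$ is invariant under translation by $A^\perp$.
\item When a complex number $a$ acts on $W$ by multiplication, $a.\chi$ denotes the character $\lambda\mapsto\chi(a\lambda)$.
\end{itemize}
\end{notation}

\section{An action of units on a six-dimensional torus}\label{torus}

\subsection{The number field}

Let $\alpha=1+2\cos\frac{6\pi}7$ and $F=\Q(\alpha)$, a totally real cubic field. The number $\alpha$ is negative, while its conjugates $1+2\cos\frac{2\pi}7$ and $1+2\cos\frac{4\pi}7$ are positive. Put $K=F(\sqrt\alpha)\subset\C$ and let $\OO$ be its ring of integers. Complex conjugation is the non-trivial automorphism of $K/F$.

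The non-real embeddings of $K$ are the inclusion and its complex conjugate. There are four real embeddings $\sigma_1,\sigma_1',\sigma_2,\sigma_2'$, labelled so that $\sigma_k$ and $\sigma_k'$ agree on $F$. Define
$$\Gamma=\{u^2:\ u\in\OO^\times,\ u\bar u=1\}\subset U_0.$$
For $\gamma\in\Gamma$ we have $\sigma_k(\gamma)>0$ and $\sigma_k'(\gamma)=\sigma_k(\gamma)^{-1}$. Actions of $\Z^2$ on $\T^6$ with this configuration of eigenvalues appear in the work of Damjanovi\'c and Katok \cite{DK10}.

\begin{lemma}\label{units} (i). The map $\gamma\mapsto(\log\sigma_1(\gamma),\log\sigma_2(\gamma))$ is an isomorphism from $\Gamma$ onto a lattice in $\R^2$. Each real embedding maps $\Gamma$ onto a dense subgroup of $\R_{>0}$.

(ii). Consider the characters $\gamma\mapsto\sigma(\gamma)^w$, where $\sigma$ is an embedding of $K$ and $w\geq1$ is an integer. If two of them agree on a subgroup of finite index, then they agree on $\Gamma$.

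(iii). If $\Gamma'<\Gamma$ has finite index, then every non-zero $\Gamma'$-invariant subgroup of $\OO$ has finite index.

(iv). $\OO$ is dense in $\C$.\end{lemma}

\begin{proof} By Dirichlet's theorem the unit groups of $K$ and $F$ have ranks $4$ and $2$. The image of the relative norm contains all squares of units of $F$, so its kernel has rank $2$. The only roots of unity in $K$ are $\pm1$. Hence $\Gamma\cong\Z^2$. The map in (i) determines the absolute values of all conjugates of $\gamma$, so it is injective with discrete image. A subgroup of $\R_{>0}$ of rank two is dense. This proves (i).

A character in (ii) is either positive and injective, or of the form $\gamma\mapsto\gamma^{\pm w}$. Characters of different kinds cannot agree on a subgroup of finite index. The ratio of two characters of the same kind has torsion-free image. This gives (ii).

By (i), the six embeddings are distinct on $\Gamma$. By (ii) they are distinct on $\Gamma'$. So $\Q[\Gamma']=K$, which implies (iii).

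Finally $\Gamma$ is dense in $U$. The closure of $\OO$ is therefore an additive group containing $U$, and so it is $\C$.\end{proof}

\subsection{Invariant measures}

The main result that we import is the following special case of \cite[Theorem 1.1]{EL22}. Its hypothesis excludes virtually cyclic factors.

\begin{theorem}{\rm(Einsiedler--Lindenstrauss \cite{EL22})}\label{EL} Let $\Gamma\cong\Z^2$ act by automorphisms on a free abelian group $L$ of finite rank. Suppose that each subgroup of finite index in $\Gamma$ acts faithfully on each non-zero subgroup of $L$ that it preserves. Let $\mu$ be an invariant ergodic measure on the torus $X=\widehat L$.

Then there are a subgroup $\Gamma'<\Gamma$ of finite index, a decomposition $\mu=\frac1J(\mu_1+\dots+\mu_J)$ into $\Gamma'$-invariant measures, and closed $\Gamma'$-invariant subgroups $H_1,\dots,H_J<X$ such that:

(1). $\Gamma$ permutes the pairs $(\mu_k,H_k)$ transitively;

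(2). $\mu_k$ is invariant under translation by $H_k$;

(3). the image of $\mu_k$ on $X/H_k$ has zero entropy for every element of $\Gamma'$.\end{theorem}

\begin{corollary}\label{ELcor} Let $L=L_1\oplus\dots\oplus L_s$, where $L_k$ is a finitely generated $\OO$-submodule of $\C$ on which $\gamma\in\Gamma$ acts as $\gamma^{w_k}$ for an integer $w_k\geq1$. Let $\mu$ be an invariant ergodic measure on $\widehat L$. Then there is a $\Gamma$-invariant subgroup $L'<L$ such that $\hat\mu$ vanishes outside $\Q L'$, and the image of $\mu$ on $\widehat{L'}$ has zero entropy for every $\gamma\in\Gamma$.\end{corollary}

\begin{proof} The action on $L\otimes\C$ is diagonalizable, and its eigencharacters are of the form in Lemma \ref{units}(ii). They are injective, so Theorem \ref{EL} applies. Let $M_k<L$ be the annihilator of $H_k$.

By Lemma \ref{units}(ii), $\Gamma$ and $\Gamma'$ have the same eigenspaces in $L\otimes\C$, and hence the same invariant subspaces. So each $\Q M_k$ is $\Gamma$-invariant, and by (1) these spaces coincide. Put $L'=\bigcap_kM_k$. It is $\Gamma$-invariant, and $\Q L'=\Q M_k$ for all $k$.

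The first assertion now follows from (2). Since $\widehat{L'}$ is a factor of each $X/H_k$, property (3) and the affinity of entropy give the second assertion for $\gamma\in\Gamma'$. Every element of $\Gamma$ has a positive power in $\Gamma'$.\end{proof}

\subsection{Closed invariant sets}

Identify $\mathrm{Hom}(\OO,\R)$ with $\R^4\oplus\C$, letting $\xi=((\xi_\sigma),z)$ correspond to
$$a\mapsto\sum_{\sigma\text{ real}}\xi_\sigma\sigma(a)+\re(za).$$
Let $\pi:\R^4\oplus\C\to\widehat\OO$ be reduction modulo $1$. An element $b\in\OO$ acts by $\xi_\sigma\mapsto\sigma(b)\xi_\sigma$ and $z\mapsto bz$. Write $\iota(z)=\pi(0,z)$. The homomorphism $\iota:\C\to\widehat\OO$ is injective by Lemma \ref{units}(iv).

The next proposition is a rigidity statement of the kind proved in \cite{W12} and \cite{M15}. We include a proof of the form that we need. Its first step follows the route through entropy taken by Bourgain, Lindenstrauss, Michel and Venkatesh \cite{BLMV09}. Its second step is the expansion argument of Furstenberg and Berend.

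\begin{proposition}\label{berend} Let $Y\subsetneq\widehat\OO$ be non-empty, closed and $\Gamma$-invariant. Then there are an integer $N\geq1$ and $R>0$ such that $Ny\in\iota(\{z:|z|\leq R\})$ for all $y\in Y$.\end{proposition}

\begin{proof} {\bf Step 1.} We show that $D=Y-Y$ is a proper subset of $\widehat\OO$. Suppose not, and fix $\gamma\in\Gamma\setminus\{1\}$. Then $\widehat\OO$ is a topological factor of $Y\times Y$, so $\gamma$ has positive topological entropy on $Y$. By the variational principle, $Y$ carries a $\gamma$-invariant measure of positive entropy.

Average this measure over a F\o lner sequence in $\Gamma$. The averages have the same $\gamma$-entropy, and entropy is upper semicontinuous for toral automorphisms \cite{Bo72,Mi76}. Passing to a limit and then to an ergodic component, we obtain a $\Gamma$-ergodic measure $\mu$ on $Y$ with $h_\mu(\gamma)>0$.

Apply Corollary \ref{ELcor} with $L=\OO$. If $L'\neq0$, then $\widehat\OO\to\widehat{L'}$ is finite-to-one by Lemma \ref{units}(iii), and $h_\mu(\gamma)=0$. Therefore $L'=0$ and $\mu$ is Haar measure. This contradicts $Y\neq\widehat\OO$.

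{\bf Step 2.} We claim that there is $\delta>0$ such that
\begin{equation}\label{isolated}|\xi|<\delta,\ \pi(\xi)\in D\quad\Longrightarrow\quad\xi\in\{0\}\oplus\C.\end{equation}
Otherwise there is a sequence $\xi^{(n)}\to0$ with $\pi(\xi^{(n)})\in D$ and $\xi^{(n)}_\sigma\neq0$ for a fixed real embedding $\sigma$. After relabelling, $\sigma=\sigma_1$. By Lemma \ref{units}(i) we may choose $\gamma_n\in\Gamma$ with
$$\log\sigma_1(\gamma_n)=-\log|\xi^{(n)}_{\sigma_1}|+O(1),\qquad\log\sigma_2(\gamma_n)=O(1).$$
The $\sigma_1$-coordinate of $\gamma_n\xi^{(n)}$ stays away from $0$ and $\infty$, and all other coordinates tend to $0$. Hence $\pi(\xi)\in D$ for some $\xi\neq0$ on the $\sigma_1$-axis.

As $\sigma_1(\Gamma)$ is dense in $\R_{>0}$, the closed invariant set $D$ contains $\pi(\R_{>0}\xi)$. This half-line is dense by Kronecker's theorem, because $\sigma_1$ is injective on $\OO$. This contradicts Step 1.

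{\bf Step 3.} Let $y\in Y$. By compactness and (\ref{isolated}), there are $\gamma\neq\gamma'$ in $\Gamma$ with $(\gamma-\gamma').y\in\iota(\C)$. The ideal $(\gamma-\gamma')\OO$ contains a positive integer $n_y$, and then $n_yy\in\iota(\C)$.

Cover $Y$ by finitely many sets $y_k+\pi(B_\delta)$ with $y_k\in Y$. By (\ref{isolated}), every point of $Y$ has the form $y_k+\iota(z)$ with $|z|<\delta$. The proposition follows with $N=\prod_kn_{y_k}$.\end{proof}

\section{From discontinuous characters to cosets}\label{cosets}

\subsection{A criterion for continuity}

\begin{proposition}\label{detect} Let $W$ be $\C$ or $\Qb$, and let $Z\subset\widehat W$ be non-empty, closed and invariant under $U\cap W$. If $Z|_\OO\neq\widehat\OO$, then there is $R'>0$ such that every $\chi\in Z$ has the form $\chi(t)=\re(zt)\bmod1$ with $|z|\leq R'$.\end{proposition}

\begin{proof} Let $N$ and $R$ be given by Proposition \ref{berend} for $Y=Z|_\OO$, and fix $\chi\in Z$. Every $t\in W$ with $0<|t|\leq2$ is the sum of the two numbers
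$$\frac t{|t|}\Big(\frac{|t|}2\pm\mathrm i\sqrt{1-\frac{|t|^2}4}\Big)\in U\cap W.$$
For such $t$ we therefore have $N(t.\chi)|_\OO=\iota(\ell(t))$ with $|\ell(t)|\leq2R$.

These $t$ generate $W$, and $\iota$ is injective. So the same equation defines an additive map $\ell:W\to\C$. It is $\Q$-linear, and rescaling by a rational number gives $|\ell(t)|\leq2R|t|$ for all $t$. Evaluating at $1\in\OO$, we find
$$\chi(t)=N\chi(t/N)=\tfrac1N\re\ell(t)\bmod1.$$
The map $\frac1N\re\ell$ is additive and Lipschitz, with constant $2R/N$, on a dense subgroup of $\C$. It is thus the restriction of a real linear form of norm at most $2R/N$.\end{proof}

\subsection{Lifting Haar measure}

\begin{proposition}\label{lift} Let $W=W_0\oplus W_1\oplus\dots\oplus W_s$. Here $W_0$ is a $\Q$-vector space with trivial $\Gamma$-action. For $k\geq1$, $W_k$ is a copy of $\C$ or $\Qb$ on which $\gamma$ acts as $\gamma^{w_k}$ for an integer $w_k\geq1$. Regard $\OO$ as a subgroup of $W_1$.

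If $Z\subset\widehat W$ is closed and $\Gamma$-invariant, and $Z|_\OO=\widehat\OO$, then $Z$ contains a coset of $A^\perp$ for some $\Q$-subspace $A\subsetneq W$.\end{proposition}

\begin{proof} The measures on $Z$ that project to Haar measure on $\widehat\OO$ form a non-empty compact convex set preserved by $\Gamma$. By the Markov--Kakutani theorem some of them are $\Gamma$-invariant. Let $\mu$ be an extreme point among those. Haar measure on $\widehat\OO$ is ergodic, so $\mu$ is extreme among all invariant measures, and hence ergodic.

Let $A$ be the $\Q$-span of $\{\lambda\in W:\hat\mu(\lambda)\neq0\}$. The support of $\mu$ is a union of cosets of $A^\perp$. It suffices to show that the element $1\in\OO\subset W_1$ does not lie in $A$.

Suppose that $1$ is a rational combination of $\lambda_1,\dots,\lambda_m$ with $\hat\mu(\lambda_i)\neq0$. For $\lambda\in W_0$ the function $\chi\mapsto\chi(\lambda)$ is invariant, hence almost surely constant. Deleting the $W_0$-component of $\lambda_i$ therefore does not change $|\hat\mu(\lambda_i)|$. So we may assume that all $\lambda_i$ lie in a group $L=L_1\oplus\dots\oplus L_s$ as in Corollary \ref{ELcor}, with $L_k\subset W_k$ and $\OO\subset L_1$.

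Let $L'$ be given by that corollary for the image of $\mu$ on $\widehat L$. Then $\lambda_i\in\Q L'$ for all $i$, so $1\in\Q L'$. Thus $\OO'=L'\cap\OO$ is a non-zero invariant subgroup. It has finite index in $\OO$ by Lemma \ref{units}(iii). The image of $\mu$ on $\widehat{\OO'}$ is Haar measure, which has positive entropy for each $\gamma\neq1$. But $\widehat{\OO'}$ is a factor of $\widehat{L'}$, where the entropy is zero. This is a contradiction.\end{proof}

\subsection{Moving a subspace into general position}

The subspace $A$ obtained above need not be closed. To control it we vary rotations in rational families. A {\it circle} in a compact Lie group $G$ means a continuous homomorphism $c:U\to G$. Let $G_0$ be the subgroup generated by the sets $c(U_0)$, where $c$ runs over all circles. For $G=U$ it is $U_0$.

\begin{proposition}\label{generic} Let $G$ act continuously on $V$ by linear isometries. Let $W\subset V$ be a $G_0$-invariant $\Q$-subspace, let $A\subset W$ be a $\Q$-subspace, and put $A'=\bigcap_{g\in G_0}gA$.

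(i). For every finite set $S\subset W\setminus A'$ there is $g\in G_0$ with $gS\cap A=\emptyset$.

(ii). If a closed $G_0$-invariant set $Z\subset\widehat W$ contains a coset of $A^\perp$, then it contains a coset of $(A')^\perp$.\end{proposition}

\begin{proof} (i). Write $S=\{\lambda_1,\dots,\lambda_m\}$. Choose $g_i\in G_0$ with $g_i\lambda_i\notin A$, and $\Q$-linear maps $\varphi_i:V\to\Q$ that vanish on $A$ but not at $g_i\lambda_i$.

Put $\theta(t)=(1+\mathrm it)/(1-\mathrm it)$. Every element of $U_0$ other than $-1$ equals $\theta(t)$ for a real algebraic $t$, and $-1=\theta(1)^2$. Concatenating expressions for $g_1,\dots,g_m$, we find circles $c_1,\dots,c_n$ and a number field $F'\subset\R$ such that the map
$$\Phi:(F')^n\to G_0,\qquad\Phi(t_1,\dots,t_n)=c_1(\theta(t_1))\cdots c_n(\theta(t_n))$$
takes each of the values $g_i$. (Unused variables are set equal to $0$.)

Fix a $\Q$-basis of $F'$ and identify $(F')^n$ with $\Q^M$. For $t\in F'$, the numbers
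$$\re\theta(t)=\frac{1-t^2}{1+t^2},\qquad\im\theta(t)=\frac{2t}{1+t^2}$$
lie in $F'$. Their coordinates are rational functions, over $\Q$, of the coordinates of $t$. The common denominator $N_{F'/\Q}(1+t^2)$ does not vanish at any rational point. The matrix entries of $c_k(\theta)$ on $V$ are real polynomials in $\re\theta$ and $\im\theta$.

It follows that $\Phi(t)\lambda_i$ is a finite sum of fixed vectors of $V$, with coefficients that are rational functions over $\Q$ defined on all of $\Q^M$. Hence $t\mapsto\varphi_i(\Phi(t)\lambda_i)$ is also such a function, and it is not identically zero. The product of these $m$ functions is non-zero at some $t\in\Q^M$. Take $g=\Phi(t)$.

(ii). Suppose $\chi+A^\perp\subset Z$. For each finite $S\subset W\setminus A'$ choose $g_S$ as in (i), and let $\mu_S$ be Haar measure on the coset $g_S^{-1}(\chi+A^\perp)\subset Z$. Then $\hat\mu_S=0$ on $S$. Let $\mu$ be a cluster point of the net $(\mu_S)$. It is supported in $Z$, and $\hat\mu$ vanishes outside $A'$. So its support is a union of cosets of $(A')^\perp$.\end{proof}

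\section{Rotations of the plane}\label{plane}

This section proves Theorem \ref{rigid}(i) for $U$ acting on $\C$.

\begin{proposition}\label{planar} Every non-empty closed $U$-invariant set $Z\subset\widehat\C$ contains a continuous character.\end{proposition}

Fix such a set $Z$.

\subsection{Algebraic rotations}

\begin{lemma}\label{linear} There is a $\Qb$-linear map $\ell:\C\to\C$ such that, for all $u,\theta\in U$, the character
$$\chi_{u,\theta}:\lambda\mapsto\re\big(u\,\ell(\theta\lambda)\big)\bmod1$$
belongs to $Z$.\end{lemma}

\begin{proof} First let $M\subset\widehat{\Qb}$ be a minimal closed $U_0$-invariant set, and suppose $M|_\OO=\widehat\OO$. By Propositions \ref{lift} and \ref{generic}, $M$ contains a coset of $(A')^\perp$ for some $U_0$-invariant subspace $A'\subsetneq\Qb$. As $U_0$ generates $\Qb$ additively, $A'$ is an ideal of the field $\Qb$, so $A'=0$. Then $M=\widehat{\Qb}$, which is not minimal because $0$ is a fixed point. Thus $M|_\OO\neq\widehat\OO$. By Proposition \ref{detect}, all elements of $M$ are continuous.

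Now take $\chi$ in a minimal closed $U_0$-invariant subset of $Z$. For each $\lambda\in\C$, the character $a\mapsto\chi(a\lambda)$ of $\Qb$ lies in a minimal set. So there is a unique $\ell(\lambda)\in\C$ with
$$\chi(a\lambda)=\re(a\,\ell(\lambda))\bmod1\qquad\text{for all }a\in\Qb.$$
By uniqueness $\ell$ is $\Qb$-linear. For $u\in U_0$ we have $\chi_{u,\theta}=(u\theta).\chi\in Z$. The case of general $u$ follows because $Z$ is closed.\end{proof}

\subsection{Transcendental rotations}

The map $\ell$ may be unbounded on $U$, so we allow its limits to take infinite values. Let $\Omega$ be the closure of $\{\ell(\theta\,\cdot):\theta\in U\}$ in the compact space $(\C\cup\{\infty\})^\C$. For $\omega\in\Omega$, the set
$$A(\omega)=\{\lambda\in\C:\omega(\lambda)\neq\infty\}$$
is a $\Q$-subspace on which $\omega$ is $\Q$-linear.

The abelian group $U$ acts on $\Omega$ by the homeomorphisms $\omega\mapsto\omega(\theta\,\cdot)$. It therefore preserves a measure $\PP$. Define open sets
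$$E_\lambda=\{\omega\in\Omega:\lambda\in A(\omega)\}.$$
By invariance, $\PP(E_{\theta\lambda})=\PP(E_\lambda)$ for $\theta\in U$.

\begin{lemma}\label{zeroone} For every $\lambda\neq0$, the sets $E_\lambda$ and $E_1$ agree up to a $\PP$-null set.\end{lemma}

\begin{proof} Fix $\lambda\in\C$ and $\tau\in U$, and put $p=\PP(E_\lambda)$. For rational $b\in(0,1)$, the number
$$\beta_b=\frac{\tau-b}{1-b\tau}$$
lies in $U$. By invariance, the set
$$F_{D,b}=E_{\beta_b\lambda}\cap\bigcup_{n=3}^DE_{\tau^n\beta_b\lambda}$$
has measure $p_D$ independent of $b$. By Poincar\'e recurrence, $p_D\to p$ as $D\to\infty$. The set of $\omega$ that belong to $F_{D,b}$ for infinitely many $b$ has measure at least $p_D$.

Take such an $\omega$. There is $n\in[3,D]$ such that, for infinitely many $b$, the space $A(\omega)$ contains both $\beta_b\lambda$ and $\tau^n\beta_b\lambda$. For these $b$ it contains
\begin{equation}\label{blaschke}(1-b^n\tau^n)\beta_b\lambda=(\tau-b)(1+b\tau+\dots+b^{n-1}\tau^{n-1})\lambda.\end{equation}
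The right-hand side is a polynomial in $b$. It takes values in the $\Q$-subspace $A(\omega)$ at infinitely many rational points, so all its coefficients lie in $A(\omega)$. The coefficients of $b^0$ and $b^2$ are $\tau\lambda$ and $(\tau^3-\tau)\lambda$. Hence $\omega\in E_{\tau\lambda}\cap E_{\tau^3\lambda}$.

Letting $D\to\infty$ and using invariance, we get $\PP(E_\lambda\cap E_{\tau^2\lambda})\geq p$. Every element of $U$ is a square. So $E_\lambda$ and $E_{\theta\lambda}$ agree up to a null set for each $\theta\in U$.

If $\lambda\neq0$, any $\lambda'\in\C$ is a finite sum of numbers $\theta\lambda$ with $\theta\in U$. Since $A(\omega)$ is a group, $E_\lambda\subset E_{\lambda'}$ up to a null set. The lemma follows by symmetry.\end{proof}

\begin{proof}[Proof of Proposition \ref{planar}] {\bf Case 1:} $\PP(E_1)<1$. Let $S\subset\C\setminus\{0\}$ be finite. By Lemma \ref{zeroone}, some $\omega\in\Omega$ is infinite on all of $S$. So there are $\theta\in U$ for which $\min_{\lambda\in S}|\ell(\theta\lambda)|$ is arbitrarily large.

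Let $\mu_\theta$ be the distribution of $\chi_{u,\theta}$ when $u$ is uniform on $U$. It is supported in $Z$, and
$$\hat\mu_\theta(\lambda)=J_0\big(2\pi|\ell(\theta\lambda)|\big),$$
where the Bessel function $J_0$ tends to $0$ at infinity. Hence Haar measure on $\widehat\C$ is a limit of measures supported in $Z$. So $Z=\widehat\C$.

{\bf Case 2:} $\PP(E_1)=1$. Now each $\omega(\lambda)$ is an almost surely finite random variable, whose distribution depends only on $|\lambda|$. Writing $\lambda$ as a sum of two unit vectors gives
$$\PP(|\omega(\lambda)|>2r)\leq2\,\PP(|\omega(1)|>r)\qquad\text{for }|\lambda|\leq2,\ r>0.$$
Together with $\omega(n\lambda)=n\,\omega(\lambda)$, this shows that $\omega(\lambda)\to0$ in probability as $\lambda\to0$. Approximate $x,y\in\R$ by rationals and use $\Q$-linearity. We obtain, for each pair $x,y$,
\begin{equation}\label{reallinear}\omega(x+\mathrm iy)=x\,\omega(1)+y\,\omega(\mathrm i)\quad\text{almost surely.}\end{equation}

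Choose $r$ such that $|\omega(1)|+|\omega(\mathrm i)|\leq r$ with positive probability. Given a finite set $S\subset\C$, there is an $\omega$ that satisfies this bound and satisfies (\ref{reallinear}) at all points of $S$. It is a pointwise limit of maps $\ell(\theta\,\cdot)$. A cluster point of the corresponding characters $\chi_{1,\theta}$ lies in $Z$ and agrees on $S$ with $j(z)$, where $z=\re\omega(1)+\mathrm i\re\omega(\mathrm i)$.

Thus the compact sets
$$\{z\in\C:\ |z|\leq r,\ j(z)\text{ agrees on }S\text{ with some element of }Z\}$$
are non-empty, and they decrease as $S$ grows. If $z$ lies in all of them, then $j(z)\in Z$ because $Z$ is closed.\end{proof}

\section{Rigidity for compact connected groups}\label{general}

\subsection{Invariant subgroups}

\begin{lemma}\label{realsub} Under Condition \ref{condG}, every $G$-invariant additive subgroup $A<V$ is a real subspace.\end{lemma}

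\begin{proof} Let $\lambda\in A$. Let $V_\lambda$ be the real span of the vectors $gX\lambda$, with $g\in G$ and $X$ in the Lie algebra of $G$. It is $G$-invariant. Since $G$ is connected, it fixes the image of $\lambda$ in $V/V_\lambda$. This quotient is isomorphic to the orthogonal complement of $V_\lambda$, so it has no non-zero fixed vector. Hence $\lambda\in V_\lambda$.

Choose a basis $g_1X_1\lambda,\dots,g_nX_n\lambda$ of $V_\lambda$. The map
$$(t_1,\dots,t_n)\mapsto\sum_k\big(g_k\exp(t_kX_k)\lambda-g_k\lambda\big)$$
takes values in $A\cap V_\lambda$, and its differential at $0$ is an isomorphism onto $V_\lambda$. So $A$ contains a neighbourhood of $0$ in $V_\lambda$, and hence all of $V_\lambda$. In particular $\R\lambda\subset A$.\end{proof}

\subsection{Semisimple groups}

\begin{proposition}\label{semisimple} Assume Condition \ref{condG} with $G$ semisimple, and let $Z\subset\widehat V$ be non-empty, closed and invariant. Then either $Z=j(C)$ for a compact set $C\subset V$, or $Z$ contains a coset of $(V')^\perp$ for some invariant real subspace $V'\subsetneq V$.\end{proposition}

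\begin{proof} Each circle $c$ in $G$ gives a decomposition $V=W_0\oplus W_1\oplus\dots\oplus W_s$. Here $W_0$ is the fixed space of $c$, and for $k\geq1$ we may identify $W_k$ with $\C$ so that $c(\theta)$ acts as $\theta^{w_k}$ with $w_k\geq1$. Call such a $W_k$ a {\it rotating plane}. Every element of $G$ lies in a torus, so $G$ is generated by circles. A vector orthogonal to all rotating planes is therefore fixed by $G$. Hence finitely many rotating planes span $V$.

For each rotating plane $P\cong\C$, the set $Z|_P$ is closed and $U$-invariant. Suppose first that its restriction to $\OO\subset P$ is never all of $\widehat\OO$. By Proposition \ref{detect}, the elements of $Z$ are then given on each $P$ by linear forms of bounded norm. As finitely many planes span $V$, we get $Z=j(C)$ for a bounded set $C$. Since $j$ is continuous and injective, $C$ is closed.

Otherwise, apply Proposition \ref{lift} to the action of $\Gamma$ through the relevant circle. It shows that $Z$ contains a coset of $A^\perp$ for some $\Q$-subspace $A\subsetneq V$.

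The subgroup $G_0$ is normal in $G$, and it contains non-central elements of each simple factor. A non-central normal subgroup of a compact connected simple Lie group, closed or not, is the whole group \cite{vdW33}. Hence $G_0=G$. By Proposition \ref{generic}, $Z$ contains a coset of $(V')^\perp$ with $V'=\bigcap_{g\in G}gA\subsetneq V$. By Lemma \ref{realsub}, $V'$ is a real subspace.\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem \ref{rigid}] Part (ii) follows from Proposition \ref{semisimple}, since irreducibility forces $V'=0$. We prove (i) in three cases.

{\bf Case 1:} $G$ is semisimple. We use induction on $\dim V$, the case $V=0$ being trivial. By Proposition \ref{semisimple}, we may assume that for some invariant subspace $V'\subsetneq V$ the set
$$Z'=\{\chi'\in\widehat{V'}:\text{ every extension of }\chi'\text{ to }V\text{ lies in }Z\}$$
is non-empty. It is invariant, and it is closed because the restriction map $\widehat V\to\widehat{V'}$ is open. By induction $Z'$ contains a continuous character. Any continuous extension of that character lies in $Z$.

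{\bf Case 2:} $G$ is a torus. Then $V$ is a sum of planes $P\cong\C$, on each of which $G$ acts through a surjective homomorphism to $U$. Let $M\subset Z$ be a minimal closed invariant set. Each $M|_P$ is minimal for $U$, and contains a continuous character by Proposition \ref{planar}. The orbit of that character is compact, so it is all of $M|_P$. Thus the elements of $M$ are continuous on each plane, and hence on $V$.

{\bf Case 3:} $G$ is arbitrary. Its commutator subgroup $G'$ is compact, connected and semisimple, and $G/G'$ is a torus. Write $V=V_1\oplus V_2$, where $V_1$ is the space of $G'$-fixed vectors and $V_2$ is its orthogonal complement. By Case 2, $Z|_{V_1}$ contains a continuous character $\chi_1$. The set
$$\{\chi_2\in\widehat{V_2}:(\chi_1,\chi_2)\in Z\}$$
is non-empty, closed and $G'$-invariant. By Case 1 it contains a continuous character $\chi_2$. Then $(\chi_1,\chi_2)$ is a continuous element of $Z$.\end{proof}

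\section{Covering results}\label{covering}

\subsection{Open periodic sets}

\begin{proof}[Proof of Theorem \ref{cover}] The condition is clearly necessary. Conversely, suppose that $E$ meets every orbit. Let $\Lambda$ be a lattice of periods of $E$, and let $\Lambda^*\subset V$ be its dual lattice. Restriction defines a continuous map
$$\rho:\widehat V\to\widehat{\Lambda^*}=V/\Lambda$$
with $\rho(j(x))=x+\Lambda$. The set $\widetilde E=\rho^{-1}(E/\Lambda)$ is open, and $j^{-1}(\widetilde E)=E$.

The set $\widehat V\setminus\bigcup_{g\in G}g\widetilde E$ is closed and invariant. It contains no continuous character, because $j$ is equivariant and $\bigcup_ggE=V$. By Theorem \ref{rigid}(i) it is empty. Since $\widehat V$ is compact, it is covered by finitely many sets $g_k\widetilde E$. Taking preimages under $j$ gives $V=\bigcup_kg_kE$.\end{proof}

\subsection{Neighbourhoods of closed subgroups}

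\begin{proof}[Proof of Theorem \ref{subgroup}] Assume (i). If $H$ did not span $V$, then finitely many slabs of bounded width would cover $V$, which is impossible. Choose $r>0$ with $H\cap B_{2r}\subset H^0$. Let $|x|<r$ and $0<\epsilon<r$. Some point of $Gx$ is within $\epsilon$ of $H$, and hence of $H^0$. Since $Gx$ is compact, letting $\epsilon\to0$ shows that $Gx$ meets $H^0$. As $H^0$ is a real subspace, the same holds for all $x$ by scaling.

Assume (ii). The space $V_0$ of $G$-fixed vectors lies in $H^0$. Let $V_1$ be its orthogonal complement and put $H_1=H\cap V_1$, so that $H=V_0\oplus H_1$. The group $H_1$ spans $V_1$, and so contains a lattice of $V_1$. It also meets every orbit in $V_1$. Theorem \ref{cover} therefore applies to the $\epsilon$-neighbourhood of $H_1$ in $V_1$. Adding $V_0$ gives (i).\end{proof}

\begin{proof}[Proof of Corollary \ref{examples}] (i). Let $SO(d)$ act diagonally on $V=(\R^d)^{d-1}$, and let $H$ consist of the tuples with $\langle e_1,x_i\rangle\in\Z$ for all $i$. Any $d-1$ vectors have a common unit normal, so every orbit meets $H^0$. Theorem \ref{subgroup} provides $g_1,\dots,g_N$, and we take $\Theta=\{g_1e_1,\dots,g_Ne_1\}$.

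For the last assertion take $x_i=\frac12e_i$ for $1\leq i\leq d$. Every unit vector $u$ then satisfies $\max_i\|\langle u,x_i\rangle\|\geq\frac1{2\sqrt d}$.

(ii). Let $SO(d)$ act by conjugation on symmetric matrices, with the Hilbert--Schmidt norm. Let $H$ consist of the matrices whose off-diagonal entries are integers. Then $H^0$ is the space of diagonal matrices, which meets every orbit by the spectral theorem. Apply Theorem \ref{subgroup}.\end{proof}

\end{document}
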